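\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Cdim}{Cdim}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}

\begin{document}

\title[Quasisymmetric universality of carpets]{Quasisymmetric universality of Sierpi\'nski carpets and the Menger sponge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a symmetric square Sierpi\'nski carpet contains a quasisymmetric copy of every planar continuum of smaller conformal dimension. We also prove that the Menger sponge contains a quasisymmetric copy of every compact space of Nagata dimension one and smaller conformal dimension. The second result holds for every approximately self-similar, combinatorially Loewner Menger curve. In both results the threshold cannot be raised.
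\end{abstract}

\maketitle

\section{Introduction}

Sierpi\'nski carpets and Menger curves occur as boundaries of hyperbolic groups, and carpets also occur as Julia sets. In these settings the natural maps are quasisymmetric; see the survey \cite{Bo}. An embedding $f:X\to Y$ of metric spaces is \emph{quasisymmetric} if, for some homeomorphism $\eta$ of $[0,\infty)$,
$$d_X(x,y)\le t\,d_X(x,z)\quad\Longrightarrow\quad d_Y(f(x),f(y))\le\eta(t)\,d_Y(f(x),f(z)).$$
We call two metrics on a set \emph{equivalent} if the identity map between them is quasisymmetric.

The two spaces were introduced for their universality. Sierpi\'nski showed that his carpet contains a homeomorphic copy of every one-dimensional planar continuum. Menger showed that his sponge contains a homeomorphic copy of every one-dimensional compact metric space. The aim of this paper is to prove the quasisymmetric versions of these theorems.

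Dimension gives an obstruction. The \emph{Assouad dimension} $\dim_AX$ is the infimum of the numbers $q$ such that, for some $C$ and all $\Lambda\ge1$ and $r>0$, every ball of radius $r$ is covered by $C\Lambda^q$ balls of radius $r/\Lambda$. The \emph{conformal dimension} $\Cdim X$ is the infimum of the Assouad dimensions of the equivalent metrics on $X$. For nondegenerate continua one may restrict the infimum to Ahlfors regular metrics \cite{He,MT}. If $X$ embeds quasisymmetrically in $Y$, then
\begin{equation}\label{eq:mono}
\Cdim X\le\Cdim Y.
\end{equation}

Much is known about surjective maps between square carpets. Bonk and Merenkov \cite{BM1,BM2} proved that the standard carpets $S_m$, $m\ge3$ odd, are pairwise inequivalent and that their quasisymmetric self-maps are isometries. Zeng and Su \cite{ZS} proved the same for their four-hole carpets $F_{n,p}$. Recently Wang and Wen \cite{WW} classified the quasisymmetries between all self-similar square carpets whose pattern keeps the boundary squares and has Jordan holes with disjoint closures. These proofs use the fact that a homeomorphism permutes the peripheral circles. An embedding need not send peripheral circles to peripheral circles, so they do not tell when one carpet embeds in another.

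For embeddings, the closest earlier results are the following. Ha\"{\i}ssinsky \cite{Ha} showed that a carpet boundary of a hyperbolic group embeds quasisymmetrically in the round sphere if its conformal dimension is less than $2$, as announced by Bonk and Kleiner. For fractal targets, Mackay \cite{Ma} found a Cantor family of arcs in every complete, doubling, annularly linearly connected space. The dimension of his family is controlled by the doubling and connectivity constants, and not by the conformal dimension.

\subsection{Main results}
Divide $[0,1]^2$ into $b^2$ equal closed squares, $b\ge3$, and retain a proper subfamily. We require that it contains all squares meeting $\partial[0,1]^2$, that its union is connected and invariant under the isometries of $[0,1]^2$, and that whenever two retained squares meet only in a corner, a third retained square contains that corner. Repeat the pattern in every retained square. The squares retained at the various stages are called \emph{cells}, and the limit set is a \emph{symmetric square carpet}. These are the planar generalized Sierpi\'nski carpets of \cite{BB}. They include all $S_m$ and all $F_{n,p}$.

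\begin{theorem}\label{thm:carpet}
Let $Y$ be a symmetric square carpet. Every continuum $X\subset\R^2$ with $\Cdim X<\Cdim Y$ admits a quasisymmetric embedding into $Y$.
\end{theorem}

No self-similarity or local connectedness is required of $X$. For example, $X$ may be any connected Julia set or Kleinian limit set of small enough conformal dimension.

A space has \emph{Nagata dimension at most one} if there is $c>0$ such that for every $r>0$ it has a cover by sets of diameter at most $r$, with no ball of radius $cr$ meeting three of them. This property passes to subsets and is a quasisymmetric invariant \cite{LS}. The Menger sponge has it \cite{BL}, so every space that embeds quasisymmetrically in the sponge has it too.

A compact space $Y$ is \emph{approximately self-similar} if each ball $B(y,r)$ with $r\le\diam Y$, rescaled by $1/r$, is bi-Lipschitz equivalent to an open subset of $Y$, with a uniform constant. It has the \emph{disjoint arcs property} if any two paths in $Y$ can be uniformly approximated by disjoint paths. Every space homeomorphic to the Menger sponge has this property \cite{Be}. The combinatorial Loewner property of Bourdon and Kleiner is recalled in Section \ref{sec:modulus}.

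\begin{theorem}\label{thm:menger}
Let $Y$ be the Menger sponge or, more generally, an approximately self-similar, combinatorially Loewner space with the disjoint arcs property. Every compact metric space $X$ of Nagata dimension at most one with $\Cdim X<\Cdim Y$ admits a quasisymmetric embedding into $Y$.
\end{theorem}

By \eqref{eq:mono}, the threshold $\Cdim Y$ cannot be raised in either theorem. So although distinct symmetric square carpets are never quasisymmetrically equivalent \cite{WW}, embeddings order them by a single number, up to ties.

\begin{corollary}\label{cor:order}
Of two symmetric square carpets with different conformal dimensions, exactly one embeds quasisymmetrically in the other. In particular, $S_3$ embeds in $S_m$ for all odd $m\ge5$, and $F_{5,1}$ embeds in $S_m$ for all odd $m\ge7$.
\end{corollary}

Let $C_\beta$ be the Cantor set $\{0,1\}^{\mathbb N}$ with its standard ultrametric of dimension $\beta$. The classical lower bound for conformal dimension, due to Pansu and Tyson, is $\Cdim(C_\beta\times[0,1])=1+\beta$; see \cite{MT}. The product that is visible in $S_3$ does not give the value of $\Cdim S_3$ \cite{Kw}. Quasisymmetric copies of products do.

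\begin{corollary}\label{cor:product}
If $Y$ is as in Theorem \ref{thm:carpet} or Theorem \ref{thm:menger}, then
$$\Cdim Y=\sup\{1+\beta:\ C_\beta\times[0,1]\text{ embeds quasisymmetrically in }Y\}.$$
A symmetric square carpet $Y$ contains a quasisymmetric copy of a $q$-Loewner carpet for every $q\in(1,\Cdim Y)$.
\end{corollary}

\begin{corollary}\label{cor:groups}
Let $\Gamma$ and $\Gamma'$ be non-elementary hyperbolic groups. Suppose that $\partial\Gamma$ has topological dimension at most one and that $\partial\Gamma'$ is a combinatorially Loewner Menger curve. If $\Cdim\partial\Gamma<\Cdim\partial\Gamma'$, then $\Gamma$ embeds quasi-isometrically in $\Gamma'$.
\end{corollary}

\subsection{Idea of the proofs}
We choose a metric on $X$ of nearly minimal dimension. On $Y$ we need the opposite kind of information, namely many short paths. In Section \ref{sec:modulus} we construct, for every exponent below $\Cdim Y$, an equivalent metric on $Y$ with discrete pencils of curves in the sense of Semmes \cite{Se}. This does not require the conformal dimension to be known or attained. The construction refines flows scale by scale, as in \cite{Kw,AE}, and regularizes weights as in \cite{KL,Ca}.

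We then build approximate maps $X\to Y$ at finer and finer scales. The \emph{load} of such a map is the number of pieces of $X$ sent to one piece of $Y$. A \emph{separation step} makes the map injective at the current scale, but increases the load by a large constant. A \emph{spreading step} reroutes the map along random paths and halves the load. One separation step, followed by a fixed number of spreading steps, is a cycle that can be repeated forever.

Random placement followed by a local correction goes back to Kolmogorov and Barzdin and to Gromov and Guth \cite{GG}. The Lov\'asz local lemma was used for snowflake embeddings by Naor and Neiman \cite{NN}, and was combined with random delays by Leighton, Maggs and Rao \cite{LMR}.

In a carpet, independent random paths would cross, and crossings cannot be removed later. We therefore arrange the paths into grids and draw the approximating graphs of $X$ on these grids. This is done in Sections \ref{sec:graphs} and \ref{sec:roads}. The theorems are proved in Section \ref{sec:proofs}.

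\subsection{Remark}
In Theorem \ref{thm:carpet}, the symmetry of the pattern is used only to know that $Y$ is combinatorially Loewner. We do not decide the borderline case $\Cdim X=\Cdim Y$.

The letters $C$ and $c$ denote positive constants that may change from line to line. They may depend on the spaces, metrics and exponents. Unless stated otherwise, they do not depend on scales, on ratios of scales, or on the load $M$.

\section{Combinatorial modulus and pencils}\label{sec:modulus}

\subsection{The combinatorial Loewner property}
Let $(Y,d)$ be compact, doubling and path connected. A \emph{$t$-net} is a maximal subset $V$ whose points are at mutual distance at least $t$. For a family $\mathcal F$ of paths and $Q>1$, put
$$\Mod_Q(\mathcal F,V)=\inf\Big\{\sum_{v\in V}\rho(v)^Q:\ \rho\ge0,\ \sum_{B(v,t)\cap\gamma\ne\emptyset}\rho(v)\ge1\text{ for all }\gamma\in\mathcal F\Big\}.$$
Let $\mathcal F(E,F)$ be the family of paths joining $E$ to $F$. The space $Y$ is \emph{combinatorially $Q$-Loewner} \cite{BK} if there are positive increasing functions $\phi,\psi$ on $(0,\infty)$, with $\psi(0+)=0$, such that
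$$\phi(u)\le\Mod_Q(\mathcal F(E,F),V)\le\psi(u),\qquad u=\frac{\min\{\diam E,\diam F\}}{\dist(E,F)},$$
for all disjoint continua $E,F$ and all $t$-nets $V$ with $t\le\min\{\diam E,\diam F\}$.

Such a space is \emph{linearly connected}: any two points $x,y$ are joined by a path of diameter at most $Cd(x,y)$ \cite[Proposition 2.5]{BK}. If it is approximately self-similar, then $Q=\Cdim Y$; see \cite[Section 3]{BK} and \cite{Ca}. The Menger sponge is combinatorially Loewner by \cite[Theorem 4.1]{BK}. So is every symmetric square carpet, with exponent its conformal dimension, by \cite{AE}.

For the rest of this section $Y$ is combinatorially $Q$-Loewner and $\diam Y=10$. We fix $1<s<Q$ and put
$$\sigma=\frac{s}{s-1}>Q'=\frac{Q}{Q-1}.$$

We record two standard facts. First, for $t\le r$ and $\lambda\ge2$,
\begin{equation}\label{eq:annulus}
\Mod_Q\big(\mathcal F(\overline B(x,r),Y\setminus B(x,\lambda r)),V\big)\le C(\log\lambda)^{1-Q}.
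\end{equation}
For $\lambda=2$ and $t\le cr$, cover $\overline B(x,r)$ and the sphere of radius $2r$ by boundedly many continua with diameters between $cr$ and $r/4$, and use the upper bound $\psi$. For $\lambda=2$ and $t>cr$, take $\rho=1$ on the net points near $\overline B(x,r)$. The general case follows by averaging about $\log\lambda$ admissible functions with disjoint supports.

Second, for a random path $\gamma$ put $\theta(v)=\mathbb P(\gamma\cap B(v,t)\ne\emptyset)$. By the minimax theorem, every nonempty family $\mathcal F$ carries a random path, taking finitely many values, with
\begin{equation}\label{eq:dual}
\|\theta\|_{Q'}=\Mod_Q(\mathcal F,V)^{-1/Q}.
\end{equation}
By H\"older's inequality, $\mathbb P(\gamma\in\mathcal F')\le\|\theta\|_{Q'}\Mod_Q(\mathcal F',V)^{1/Q}$ for every family $\mathcal F'$.

\subsection{Random paths of small energy}

\begin{lem}\label{lem:continua}
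There is $\kappa>0$ with the following property. Let $t\le r\le1$, let $V$ be a $t$-net, and let $E,F$ be continua that meet $B(x,10r)$, with $\diam E\ge r$ and $\diam F\ge r/4$. Then there is a random path in $B(x,Cr)$ that joins $E$ to $F$, has diameter at least $r/4$, and satisfies
$$\|\theta\|_\sigma\le C\big(1+\log(r/t)\big)^{-\kappa}.$$
\end{lem}

\begin{proof}
Choose $y\in F$ and $z\in E$ in $B(x,11r)$ with $d(y,z)\ge r/3$. If $t>r/24$, join them by linear connectedness. Otherwise choose subcontinua $F'\subset F\cap\overline B(y,r/24)$ and $E'\subset E\cap\overline B(z,r/24)$ of diameter at least $r/24$. They are at least $r/4$ apart, and $\mathcal F(E',F')$ has modulus at least $c$. By \eqref{eq:annulus}, the paths in this family that stay in $B(x,Cr)$ have modulus at least $c/2$ if $C$ is large. So \eqref{eq:dual} gives a random such path with $\|\theta\|_{Q'}\le C$.

If the path meets $B(v,t)$, it also leaves $B(v,r/8)$. Hence \eqref{eq:annulus} and H\"older's inequality give $\theta(v)\le C(\log(r/t))^{-1/Q'}$. The lemma follows from $\|\theta\|_\sigma^\sigma\le\|\theta\|_\infty^{\sigma-Q'}\|\theta\|_{Q'}^{Q'}$.
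\end{proof}

Let $\delta=2^{-n}$ with $n$ large, and choose $\delta^j$-nets $V_0\subset V_1\subset\cdots$. Make $V_j$ a graph by writing $u\sim u'$ if $d(u,u')\le4\delta^j$, and denote the graph distance by $|uu'|$. Balls in these graphs have polynomial growth. By linear connectedness, points of $V_j$ at distance $O(\delta^j)$ are at bounded graph distance. These bounds do not depend on $\delta$.

\begin{lem}\label{lem:ports}
Let $\varepsilon>0$. For all small $\delta$, every $u\in V_j$ has a nonempty set $\Pi_u\subset V_{j+1}\cap B(u,2\delta^j)$ with the following property. If $u\sim u'$, then any $x\in\Pi_u$ and $y\in\Pi_{u'}$ can be joined by a random simple path in the graph $V_{j+1}$, lying in $B(u,C\delta^j)$. When $x$ and $y$ are chosen uniformly and independently, the probability $\theta_{uu'}(v)$ that this path visits $v$ satisfies $\|\theta_{uu'}\|_\sigma\le\varepsilon$. The constant $C$ does not depend on $\delta$ or $\varepsilon$.
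\end{lem}

\begin{proof}
Put $r=\delta^j$, $t=\delta r$ and $k=\lceil n^{2s}\rceil$. Since $Y$ is connected, it contains points at distances $r/k,2r/k,\dots,r$ from $u$. Let $\Pi_u$ consist of nearest points of $V_{j+1}$ to these. For large $n$ they are $r/(2k)$-separated.

Fix $x\in\Pi_u$ and $y\in\Pi_{u'}$. For $0\le i\le n$ choose a continuum $E_i(x)\subset\overline B(x,2^{-i}r)$ that contains $x$ and has diameter at least $2^{-i}r$. Choose $E_i(y)$ likewise. Lemma \ref{lem:continua} gives a random path $\gamma_0$ from $E_0(x)$ to $E_0(y)$. Given $\gamma_{i-1}$, apply it at radius $2^{-i}r$ to get a random path $\gamma_i$ from $E_i(x)$ to $\gamma_{i-1}$. Do the same at $y$, starting again from $\gamma_0$.

The union of these paths with $E_n(x)$ and $E_n(y)$ is connected. So the points $v\in V_{j+1}$ for which $B(v,t)$ meets this union contain a simple path from $x$ to $y$. Its visiting probabilities are at most $\sum_{i=0}^n(\theta_i^x+\theta_i^y)$, where $\theta_i^x$ is supported in $B(x,C2^{-i}r)$ and
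$$\|\theta_i^x\|_\sigma\le C(1+n-i)^{-\kappa},$$
and similarly for $y$. Here convexity of the norm was used to average over $\gamma_{i-1}$.

Now average over $x$ and $y$. For $i\ge i_0=\log_2k+C$, the supports of $\theta_i^x$ for distinct $x\in\Pi_u$ are disjoint, so their average has norm at most $Ck^{1/\sigma-1}=Ck^{-1/s}$. Therefore
$$\|\theta_{uu'}\|_\sigma\le Ci_0(n-i_0)^{-\kappa}+Cnk^{-1/s},$$
which tends to $0$ as $n\to\infty$.
\end{proof}

\subsection{Existence of pencils}
A \emph{$t$-chain} is a finite sequence in which consecutive points are at distance at most $t$.

\begin{prop}\label{prop:pencil}
There is an equivalent metric $\varrho$ on $Y$ that is Ahlfors $D$-regular for some $D$ and has the following property, where balls refer to $\varrho$ and $a=D(s-1)/s$. If $t\le R$ and $\varrho(x,y)\le R$, there is a random $t$-chain $\gamma$ from $x$ to $y$ that lies in $B(x,CR)$, has at most $C(R/t)^{D/s}$ points, and satisfies
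\begin{equation}\label{eq:pencil}
\E\,\#\big(\gamma\cap B(z,t)\big)\le C\Big(1+\frac{\varrho(z,x)}t\Big)^{-a}+C\Big(1+\frac{\varrho(z,y)}t\Big)^{-a}\quad\text{for all }z\in Y.
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: weights.} For $v\in V_{j+1}$ let $\hat v$ be a nearest point of $V_j$, and call $v$ a child of $\hat v$. If $|vv'|\le2$, then $|\hat v\hat v'|\le1$. Hence $|vv'|\ge2|\hat v\hat v'|-1$ for all $v,v'$. By doubling, there is a fixed power $\tau$ of $\delta$ such that each point has at most $(\delta/\tau)^\sigma$ children. We take $\delta\le\varepsilon$. The constants in this step do not depend on $\delta$ or $\varepsilon$.

For a function $h$ on $V_j$ put $\Theta h(v)=\sum_{u\sim u'}h(u)\theta_{uu'}(v)$, the sum being over ordered pairs. We construct $w_j:V_j\to(0,\infty)$ with $w_0=1$ and
\begin{equation}\label{eq:weights}
\begin{gathered}
w_j(u)\le2w_j(u')\ \text{ if }u\sim u',\qquad w_{j+1}(v)\ge\tau w_j(\hat v)+\Theta w_j(v),\\
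\sum_{\hat v=u}w_{j+1}(v)^\sigma=w_j(u)^\sigma.
\end{gathered}
\end{equation}
Given $w_j$, set
$$w'(v)=\tau w_j(\hat v)+\Theta w_j(v),\qquad w''(v)=\max_{v'\in V_{j+1}}2^{-|vv'|}w'(v').$$
Lemma \ref{lem:ports} gives $\sum_{\hat v=u}w'(v)^\sigma\le C\varepsilon^\sigma w_j(u)^\sigma$. Bound the maximum by a sum, and group the points $v'$ according to $u'=\hat v'$. By polynomial growth and the inequality $w_j(u')\le2^{|uu'|}w_j(u)$,
$$\sum_{\hat v=u}w''(v)^\sigma\le C\sum_{u'\in V_j}2^{-3\sigma|uu'|/2}\varepsilon^\sigma w_j(u')^\sigma\le C\varepsilon^\sigma w_j(u)^\sigma.$$
Fix $\varepsilon$ so that $C\varepsilon^\sigma<1$. For a child $v$ of $u$ define
$$w_{j+1}(v)=\max\{w''(v),\lambda_u2^{-|vu|}\},$$
where $|vu|$ is measured in $V_{j+1}$. Since $u$ is its own child, we can choose $\lambda_u\in[0,w_j(u)]$ so that the equality in \eqref{eq:weights} holds.

It remains to check the first inequality in \eqref{eq:weights}. Each term in the maximum changes by a factor of at most $2$ between adjacent children of $u$. If a child $v$ of $u$ is adjacent to a point that is not a child of $u$, then $|vu|\ge1/(8\delta)-1$. For small $\delta$ the second term is then less than $\tau w_j(u)$, so $w_{j+1}(v)=w''(v)$. This proves \eqref{eq:weights}. From now on $\delta$ is fixed.

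\emph{Step 2: the metric.} Give each $v\in V_j$ the mass $w_j(v)^\sigma$, and let $\mu$ be the weak limit of these measures. The descendants of $u\in V_j$ stay within $2\delta^j$ of $u$. So \eqref{eq:weights} gives
$$\mu(B_d(x,\delta^j))\asymp w_j(x_j)^\sigma,$$
where $x_j$ denotes a point of $V_j$ nearest to $x$, and $\mu$ is doubling. By the construction of David and Semmes \cite[Chapter 14]{He}, for large $D$ there is an equivalent metric $\varrho$ with $\varrho(x,y)^D\asymp\mu(B_d(x,d(x,y)))$, for which $\mu$ is Ahlfors $D$-regular. Thus
\begin{equation}\label{eq:size}
w_j(x_j)\asymp\big(\diam_\varrho B_d(x,\delta^j)\big)^a.
\end{equation}
Since $Y$ is connected and the metrics are equivalent, $w_{j+k}(x_{j+k})\le C2^{-ck}w_j(x_j)$.

\emph{Step 3: the chains.} Let $x\ne y$, and let $j_0$ be the largest integer with $d(x,y)\le10\delta^{j_0}$. We define random walks $\omega_j$ in $V_j$ from $x_j$ to $y_j$, for $j\ge j_0$. Let $\omega_{j_0}$ be a shortest path. Given $\omega_j=(u_0,\dots,u_k)$, choose independent uniform points $\xi_i\in\Pi_{u_i}$, and join consecutive ones as in Lemma \ref{lem:ports}. Join $x_{j+1}$ to $\xi_0$ and $\xi_k$ to $y_{j+1}$ by simple paths in $B_d(x,C\delta^j)$ and $B_d(y,C\delta^j)$. The result is $\omega_{j+1}$. All later walks lie within $d$-distance $C\delta^j$ of $\omega_j$.

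The expected number $e_j(v)$ of visits of $\omega_j$ to $v$ satisfies
$$e_{j+1}\le\Theta e_j+\mathbf 1_{B_d(x,C\delta^j)}+\mathbf 1_{B_d(y,C\delta^j)}.$$
The operator $\Theta$ enlarges supports by at most $C\delta^j$, and $\Theta w_j\le w_{j+1}$. Iterating, we get
$$e_j(v)\le C\sum_{\substack{j_0\le i\le j\\ d(v,x)\le C\delta^i}}\frac{w_j(v)}{w_i(x_i)}+C\sum_{\substack{j_0\le i\le j\\ d(v,y)\le C\delta^i}}\frac{w_j(v)}{w_i(y_i)}.$$
Each nonempty sum is comparable to its last term.

We may assume $t<\varrho(x,y)$. For $z\in Y$ choose $j=j(z)$ with $w_j(z_j)\asymp t^a$, so that $B_\varrho(z,t)\subset B_d(z,C\delta^j)$. Fix $J\ge j_0$ larger than all $j(z)$ and so large that $\omega_J$, with $x$ and $y$ added at its ends, is a $t$-chain for $\varrho$. This chain lies in $B_\varrho(x,CR)$.

Suppose that it meets $B_\varrho(z,t)$. If $j<j_0$, then $\varrho(z,x)\le Ct$. If $j\ge j_0$, then $\omega_j$ visits one of the boundedly many points of $V_j\cap B_d(z,C\delta^j)$. In both cases, the estimate for $e_j$ and \eqref{eq:size} bound the probability of this event by the right side of \eqref{eq:pencil}.

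Pass to a subsequence that is a $t$-chain from $x$ to $y$ with as few points as possible. Its nonconsecutive points are more than $t$ apart, so it has boundedly many points in any ball of radius $t$. This gives \eqref{eq:pencil}. Summing over a $t$-net of $B_\varrho(x,CR)$, we see that the expected number of points is at most $C(R/t)^{D-a}=C(R/t)^{D/s}$. Finally, condition on the number of points being at most twice this bound. This event has probability at least $1/2$, so \eqref{eq:pencil} persists.
\end{proof}

Let $t\le R\le\diam_\varrho Y$ and $T=R/t$. By a \emph{random point} of a $\varrho$-ball of radius $R$ we mean a uniformly chosen point $\xi$ of a $t$-net of that ball. Ahlfors regularity gives $\mathbb P(\xi\in B(z,u))\le C(u/R)^D$ for $u\ge t$. Let $\gamma$ be the chain of Proposition \ref{prop:pencil} between random points of two such balls, whose centres are within distance $R$. Since $a<D$, averaging \eqref{eq:pencil} gives
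\begin{equation}\label{eq:spread}
\mathbb P(\xi\in B(z,t))\le CT^{-D},\qquad\E\,\#\big(\gamma\cap B(z,t)\big)\le CT^{-a}.
\end{equation}

\section{Auxiliary results}\label{sec:aux}

\subsection{An iteration scheme}
In the next statement $(X,d_X)$ and $(Y,\varrho)$ are compact, and the maps need not be continuous.

\begin{prop}\label{prop:iteration}
For $0<r\le r_0$, $0<R\le R_0$ and $M\ge1$, let $\cS(r,R,M)$ be a set of maps $X\to Y$. Suppose that these sets increase with $M$, that one of them is nonempty, and that the following hold for some $A\ge1$.
\begin{enumerate}
\item[(A0)] If $f\in\cS(r,R,M)$ and $d_X(x,x')\le r/A$, then $\varrho(f(x),f(x'))\le AR$.
\item[(A1)] (Spreading.) There are $\Lambda,T\ge2$ and $M_0$ such that, for $M\ge M_0$, every $f\in\cS(r,R,2M)$ is within uniform distance $AR$ of some $f'\in\cS(r/\Lambda,R/T,M)$.
\item[(A2)] (Separation.) For every $M$ there is $c_M>0$ such that for every large $T_1$ there are $\Lambda_1\ge2$ and $M_1$ as follows. Every $f\in\cS(r,R,M)$ is within uniform distance $AR$ of some $f'\in\cS(r/\Lambda_1,R/T_1,M_1)$ with
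$$\varrho(f'(x),f'(x'))\ge c_MR\quad\text{whenever }d_X(x,x')\ge Ar.$$
\end{enumerate}
Then there are $\alpha>0$ and $f:X\to Y$ with $\varrho(f(x),f(x'))\asymp d_X(x,x')^\alpha$. In particular, $f$ is a quasisymmetric embedding.
\end{prop}

\begin{proof}
By (A1), some $\cS(r,R,M_0)$ is nonempty. Let $c=c_{M_0}$, take $T_1\ge\max\{2,8A/c\}$ in (A2), and choose $k$ with $2^kM_0\ge M_1$. One application of (A2), followed by $k$ applications of (A1), returns the load to $M_0$. Repeat this cycle. After $i$ cycles the scales are
$$r^{(i)}=r(\Lambda_1\Lambda^k)^{-i},\qquad R^{(i)}=R(T_1T^k)^{-i}.$$
Each step at least halves the second scale. So the maps converge uniformly to a map $f$, and each map of the sequence with second scale $R'$ is within $2AR'$ of $f$. By (A0) and (A2),
\begin{align*}
d_X(x,x')\le r^{(i)}/A&\ \Longrightarrow\ \varrho(f(x),f(x'))\le5AR^{(i)},\\
d_X(x,x')\ge Ar^{(i)}&\ \Longrightarrow\ \varrho(f(x),f(x'))\ge cR^{(i)}-4AR^{(i)}/T_1\ge cR^{(i)}/2.
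\end{align*}
As $X$ and $Y$ are bounded, the claim follows with $\alpha=\log(T_1T^k)/\log(\Lambda_1\Lambda^k)$.
\end{proof}

\subsection{From expected load to maximal load}

\begin{lem}\label{lem:LLL}
For every $K\ge1$ there is $M_0$ such that the following holds for $M\ge M_0$. Let $Z_1,Z_2,\dots$ be finitely many functions of a finite family of independent random variables. Suppose that each $Z_i$ depends on at most $KM$ of the variables, changes by at most $K$ when one variable changes, and shares variables with at most $K$ other $Z_j$. If $\E Z_i\le M/2$ for all $i$, then with positive probability $Z_i\le M$ for all $i$.
\end{lem}

\begin{proof}
The bounded differences inequality gives $\mathbb P(Z_i>M)\le\exp(-M/(2K^3))$. For large $M$ this is less than $1/(e(K+1))$, and the Lov\'asz local lemma applies. See \cite{AS} for both tools.
\end{proof}

\subsection{Nagata dimension one}
The edges of a graph are identified with unit intervals.

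\begin{lem}\label{lem:nerve}
Let $X$ be compact, doubling and of Nagata dimension at most one. For each $r>0$ there are a finite graph $N$ of bounded degree without isolated vertices, points $x_v\in X$ indexed by its vertices, and a map $\pi:X\to N$ such that:
\begin{enumerate}
\item $d_X(x_v,x_w)\le r$ for adjacent $v,w$, and each ball of radius $r$ contains $x_v$ for at most $C$ vertices $v$;
\item $d_X(x,x_v)\le r$ if $\pi(x)=v$ or $\pi(x)$ is interior to an edge at $v$;
\item if $d_X(x,x')\le cr$, then $\pi(x)$ and $\pi(x')$ lie on a common edge, at distance at most $Cd_X(x,x')/r$.
\end{enumerate}
\end{lem}

\begin{proof}
Take a cover by nonempty sets $U_v$ of diameter at most $r/4$ such that no ball of radius $4cr$ meets three of them, where $c\le1/16$. Choose $x_v\in U_v$. Join $v$ to $w$ if some such ball meets both $U_v$ and $U_w$. Let the barycentric coordinates of $\pi(x)$ be proportional to $(cr-\dist(x,U_v))_+$. Attach to each isolated vertex a new vertex with the same marked point. The bounds in (1) on the number of vertices, and the degree bound, follow from doubling. The other assertions are immediate.
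\end{proof}

\begin{lem}\label{lem:porous}
If $X\subset\R^2$ is compact and $\Cdim X<2$, then every square of side $\ell$ contains a disc of radius $c\ell$ that misses $X$.
\end{lem}

\begin{proof}
Nagata dimension is an integer bounded by the Assouad dimension \cite{LR}, and it is a quasisymmetric invariant \cite{LS}. So $X$ has Nagata dimension at most one. Suppose that every point of the concentric square of side $\ell/2$ is within $c\ell$ of $X$. If $c$ is small, the $2c\ell$-neighbourhoods of the members of a Nagata cover at scale $\ell/4$ cover this square with multiplicity two, and none of them meets opposite sides. This contradicts Lebesgue's covering theorem.
\end{proof}

\subsection{Uniformly disjoint arcs}

\begin{lem}\label{lem:arcs}
Let $Y$ be as in Theorem \ref{thm:menger}, with any equivalent metric. For each $\varepsilon>0$ there is $c(\varepsilon)>0$ with the following property. If $\gamma_1,\gamma_2$ are paths in a ball of radius $R\le\diam Y$, there are paths $\gamma_1',\gamma_2'$ at distance at least $c(\varepsilon)R$ from each other, such that $\gamma_i'$ lies within $\varepsilon R$ of $\gamma_i$ and its endpoints are within $\varepsilon R$ of the corresponding endpoints of $\gamma_i$.
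\end{lem}

\begin{proof}
On corresponding balls, rescaled to unit size, a quasisymmetry of a connected space and its inverse have uniform moduli of continuity. So it suffices to treat the approximately self-similar metric.

Suppose first that $R\ge\diam Y/4$. Fix a finite cover of $Y$ by sets of diameter less than $\varepsilon\diam Y/8$. The \emph{type} of a path records which sets it meets and which contain each endpoint. There are finitely many pairs of types. For each, choose a representative pair of paths and disjoint approximations of them within $\varepsilon\diam Y/8$. These approximations serve for all pairs of the same types.

Now let $R<\diam Y/4$, and let the paths lie in $B(x,R)$. Let $F$ be the rescaled bi-Lipschitz map of $B(x,4R)$ onto an open set. The boundary of $F(B(x,2R))$ lies in the image of the sphere of radius $2R$, so it is at a definite distance from $F(B(x,R))$. By linear connectedness, $F(B(x,2R))$ contains a definite neighbourhood of $F(B(x,R))$. Apply the first case to $F\circ\gamma_1$ and $F\circ\gamma_2$, with a smaller $\varepsilon$, and pull back by $F$.
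\end{proof}

\section{Plane graph approximations}\label{sec:graphs}

In this section and the next, $X$ and $Y$ are as in Theorem \ref{thm:carpet}, $X$ is not a point, and $Q=\Cdim Y<2$. Choose an equivalent metric $d_X$ on $X$ and a number $q$ with $\dim_A(X,d_X)<q<Q$. Choose $s\in(1,Q)$, and an equivalent Ahlfors $s_1$-regular metric $d_1$ on $Y$, with $s$ and $s_1$ so close to $Q$ that
\begin{equation}\label{eq:exponents}
\frac q{s-1}<1+\frac1{s_1-1}.
\end{equation}
Let $\varrho$, $D$ and $a$ be given by Proposition \ref{prop:pencil}. We write $\ell(S)$ for the Euclidean side length of a square $S$, and $\lambda S$ for the concentric square of side $\lambda\ell(S)$.

\subsection{Planar maps}
A \emph{plane graph} is a finite graph embedded in $\R^2$ with polygonal edges. A \emph{thickening} of it is a regular neighbourhood, divided into a disc for each vertex and a band for each edge. Thickenings are unique up to ambient isotopy. An arc in a thickening \emph{follows} the walk $(P_0,\dots,P_k)$ if it passes in turn through the discs of these vertices, crossing the bands between them lengthwise.

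Let $g:N\to G$ be a map between the vertex sets of plane graphs that sends adjacent vertices to adjacent or equal vertices. We call $g$ \emph{planar} if an orientation-preserving homeomorphism of $\R^2$ carries $N$ into a thickening of $G$ as follows. Each vertex $v$ goes into the disc of $g(v)$. An edge $vw$ stays in that disc if $g(v)=g(w)$, and follows the walk $(g(v),g(w))$ otherwise. Such a homeomorphism carries a thin thickening of $N$ into that of $G$, compatibly with discs and bands. Hence compositions of planar maps are planar.

Let $N^{(L)}$ be $N$ with each edge subdivided into $L$ edges. Suppose that an isotopic copy of $N$ lies in a thickening of $G$, with each edge following a walk $(P_0,\dots,P_k)$, $k\le L$. Then any choice, for each edge, of a nondecreasing surjection $\{0,\dots,L\}\to\{0,\dots,k\}$ defines a planar map $N^{(L)}\to G$. One only has to place the subdivision points accordingly.

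\subsection{Graphs approximating $X$}
Let $r<\diam_{d_X}X$. Let $\cX_r$ be the family of maximal closed dyadic squares $S$ that meet $X$ and satisfy $\diam_{d_X}(3S\cap X)\le r$. It is a finite cover of $X$ by squares with disjoint interiors.

If $S,S'\in\cX_r$ and $S'$ meets $2S$, then $\ell(S')\ge\ell(S)/4$. Otherwise the triple of the parent of $S'$ would lie in $3S$, contrary to maximality. So touching squares have comparable sides, and a square disjoint from $S$ is at distance at least $\ell(S)/4$ from it. If $S$ and $S'$ touch, then $\diam_{d_X}((S\cup S')\cap X)\le r$.

Since $X$ is connected, $3S\cap X$ has Euclidean diameter at least $\ell(S)$. By maximality and quasisymmetry, its $d_X$-diameter is comparable to $r$. Hence, for $x\in2S\cap X$ and $x'\in X$, the ratio $d_X(x,x')/r$ is small if and only if $|x-x'|/\ell(S)$ is small, with uniform bounds. This has three consequences.
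\begin{enumerate}
\item[(X1)] Squares of $\cX_r$ that contain points of $X$ at $d_X$-distance at most $cr$ touch.
\item[(X2)] Each $S'\in\cX_{r/\Lambda}$ lies in some $S\in\cX_r$, and $\ell(S')/\ell(S)\to0$ uniformly as $\Lambda\to\infty$.
\item[(X3)] Each $S\in\cX_r$ meets at most $C\Lambda^q$ squares of $\cX_{r/\Lambda}$.
\end{enumerate}
For (X3), combine (X1) at scale $r/\Lambda$ with $\dim_A(X,d_X)<q$.

Let $N_r$ be the union of the boundaries of the squares of $\cX_r$, with their corners as vertices. It is a plane graph of degree at most $4$, and the boundary of each square consists of boundedly many edges.

\begin{lem}\label{lem:source}
There is $C_0$ such that for all $L\ge1$ and $\Lambda\ge C_0L$ there is a planar map $\pi:N_{r/\Lambda}\to N_r^{(L)}$ that sends the vertices lying in any $S\in\cX_r$ into $\partial S$.
\end{lem}

\begin{proof}
Write $N'=N_{r/\Lambda}$. By Lemma \ref{lem:porous}, each $S\in\cX_r$ contains a disc $O_S$ of radius $c\ell(S)$ whose double lies in $S\setminus X$. By (X2), $N'$ misses $\overline O_S$ if $C_0$ is large. Remove these discs from the union of the squares, and add a very thin outer collar. We get a regular neighbourhood of $N_r$ that contains $N'$ in its interior.

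For an edge $e$ of $N_r$, take the radial segments from the middle third of $e$ to $O_S$, for each square $S$ along $e$. On a side of $e$ with no square, take segments across the collar instead. These segments fill a band $B_e$, and the $B_e$ are the bands of a thickening of $N_r$. We perturb the two ends of $B_e$ so that they contain no vertex of $N'$.

The ends are at Euclidean distance at least $c\ell(S)$. So a path in $N'$ that joins them runs along a chain of touching squares of $\cX_{r/\Lambda}$, the first and last of which contain points of $X$ at $d_X$-distance at least $cr$. The path therefore has at least $c\Lambda$ edges, and we choose $C_0$ so that this exceeds $L+3$.

Regard $N'\cap B_e$ as a graph, with additional vertices on the ends of $B_e$. For $1\le i\le L$, let $K_i$ be the union of the first end with the subgraph spanned by the vertices at graph distance at most $i$ from that end. It is connected and misses the second end. Take thin regular neighbourhoods of the $K_i$ in $B_e$, each in the relative interior of the next. The boundary of the $i$th contains an arc $\alpha_i$ that crosses $B_e$ and separates its ends. The arcs $\alpha_i$ are disjoint. The arc $\alpha_i$ meets only edges that join vertices at distances $i$ and $i+1$, and it meets each at most once.

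Thus each edge of $N'$ has at most one crossing with all these arcs together. Take thin neighbourhoods of the arcs as bands, and the remaining pieces as discs. This is a thickening of an isotopic copy of $N_r^{(L)}$. Let $\pi$ send each vertex of $N'$ to the disc containing it.
\end{proof}

By (X3), $\pi$ sends at most $C\Lambda^q$ vertices into any closed edge of $N_r$.

\subsection{Graphs approximating $Y$}
For $R<\diam_\varrho Y$, let $\cY_R$ be the family of maximal cells $P$ with $\diam_\varrho(P\cap Y)\le R$. Distances between cells, in $\varrho$, refer to their intersections with $Y$. The set $P\cap Y$ is a scaled copy of $Y$. It contains $\partial P$ and a point at distance $\ell(P)/b$ from $\partial P$.

By quasisymmetry, $\diam_\varrho(P\cap Y)\asymp R$. Moreover, for $y\in P\cap Y$ and $y'\in Y$, the ratio $\varrho(y,y')/R$ is small, or bounded, if and only if $|y-y'|/\ell(P)$ is. Consequently:
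\begin{enumerate}
\item[(Y1)] The cells of $\cY_R$ within $\varrho$-distance $CR$ of $P$ are bounded in number and have sides comparable to $\ell(P)$. Those within $\varrho$-distance $cR$ touch $P$.
\item[(Y2)] The cell $P$ contains at most $CT^D$ cells $P'\in\cY_{R/T}$, and $\ell(P')/\ell(P)\to0$ uniformly as $T\to\infty$.
\end{enumerate}
Let $G_R$ be the graph with vertex set $\cY_R$, in which two cells are adjacent if they share a segment. It is a plane graph of bounded degree. We thicken it by taking slightly shrunken cells as discs, with short bands across the common segments. The corner condition on the pattern passes to cells of every stage, since the boundary squares are retained. So two cells that meet only in a corner have a common neighbour in $G_R$.

\section{Grids in the carpet}\label{sec:roads}

\subsection{Roads}
Fix a small number $\varepsilon=b^{-k}$. In each $P\in\cY_R$ draw four \emph{ring segments}. They are parallel to the four sides of $P$, at distance $\varepsilon\ell(P)$ from them, and they end at distance $\varepsilon\ell(P)/2$ from $\partial P$. If $P$ and $P'$ are adjacent, their common segment is a side of the smaller cell. Draw a \emph{bridge segment} perpendicular to it, through a point that divides it in the ratio $1:(b-1)$. The bridge reaches depth $2\varepsilon\ell(P)$ in $P$ and depth $2\varepsilon\ell(P')$ in $P'$. By (Y1), if $\varepsilon$ is small, the bridges are disjoint and each crosses exactly one ring segment in each of its two cells.

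Each segment is the \emph{axis} of a \emph{road}. This is a thin rectangle around the segment, which stops short of both endpoints by its own width. The width is $\varepsilon^2\ell(P)$, where for a bridge $P$ is the smaller cell. Parallel roads are disjoint. Perpendicular roads are disjoint or cross completely in a \emph{junction}. A \emph{lane} is a segment parallel to the axis that runs the whole length of a road.

Let $K\subset[0,1]$ be the Cantor set with digits $0$ and $b-1$ in base $b$. Then $Y$ contains $K\times[0,1]$ and $[0,1]\times K$, and the same holds in every cell after rescaling. The points $\varepsilon$, $1-\varepsilon$, $1/b$ and $1-1/b$ belong to $K$. Hence every axis lies in $Y$, and every road has infinitely many lanes that lie in $Y$ and on no $b$-adic grid line. We call these lanes \emph{exact}.

\subsection{Drawing a graph on the lanes}

\begin{lem}\label{lem:drawing}
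Let $N$ be a plane graph of degree at most $4$, and let $g:N\to G_R$ be a planar map whose fibres have at most $M$ vertices. There are disjoint trees $\tau_v$, one for each vertex $v$, and disjoint arcs $\gamma_e$, one for each edge $e=vw$, with the following properties.
\begin{enumerate}
\item The arc $\gamma_e$ joins $\tau_v$ to $\tau_w$ and meets the trees only in its endpoints. Contracting the trees gives a plane graph ambient isotopic to $N$.
\item $\tau_v\subset g(v)$ and $\gamma_e\subset g(v)\cup g(w)$.
\item There is a system of at most $CM$ lanes in each road such that each $\tau_v$ and each $\gamma_e$ consists of at most $C$ segments of these lanes. The segments end at crossings of these lanes, and no lane carries two segments.
\item The tree $\tau_v$ contains a segment, its \emph{track}, that runs in the left ring road of $g(v)$ from the bottom junction to the top junction.
\end{enumerate}
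\end{lem}

\begin{proof}
Place $N$ in the thickening of $G_R$ according to $g$, and consider a cell $P$ with $g^{-1}(P)\ne\emptyset$. Its disc contains at most $M$ vertices, some edges between them, and some half-edges that run to the boundary of the disc. We call the latter \emph{exits}. Without creating crossings, add auxiliary edges to make the graph in the disc connected, and add an auxiliary arc from the top left corner of the disc to a vertex, the root. Attach a short free half-edge to every vertex. Choose a spanning tree of the graph on the vertices in the disc.

Going clockwise around the tree from the auxiliary arc, we meet in a linear order the half-edges that are not in the tree. They are the exits, the free half-edges, and the halves of the edges outside the tree. The halves are matched in pairs, without crossings. No exit lies between two matched halves, because both the exit and the auxiliary arc reach the boundary of the disc.

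We redraw this picture in the inner halves of the left, bottom and top ring roads. Draw each vertex as a horizontal bar in the bottom left junction, on a lane of its own, with each child above its parent. Draw each tree edge as a vertical segment between two bars. Draw every other half-edge as a vertical segment from its bar up to the top left junction. Give the vertical segments distinct lanes, from left to right in the order of a clockwise depth-first traversal. Each subtree then occupies a consecutive block of lanes, so there are no crossings. In the top left junction, join matched halves by horizontal segments on distinct lanes, with outer pairs higher. Let the free half-edges end below all these segments. The tree $\tau_v$ is the bar of $v$ together with its free half-edge, which is the track.

Continue the exits up into the outer half of the top ring road, and then clockwise around $P$ in the outer halves of the ring roads, each on its own lanes. The leftmost exit takes the outermost lanes. This is the exit whose band comes first in clockwise order from the top left corner, so it can turn off onto its bridge without crossing the others. The remaining exits turn off in the same way, one after another. On a bridge, the exits from the two cells arrive in matching orders, as they did in the original band, and we join them on distinct lanes.

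In each cell we have redrawn a connected graph with the same cyclic orders at its vertices and along the boundary. So the isotopy type is unchanged. Erasing the auxiliary edges completes the proof.
\end{proof}

The drawing is determined by the order of the lanes in each road. We may move the lanes in any way that preserves this order.

\subsection{Bending the lanes}
Straight lanes are too few to reach the conformal dimension of $Y$. We replace them by paths obtained from the pencils. Write $G'=G_{R/T}$.

\begin{lem}\label{lem:wires}
For all large $T$ there are an integer $m\asymp T^a$, depending only on $T$, a choice of $m$ lanes in each road, and an orientation-preserving piecewise linear homeomorphism $\Phi$ of $\R^2$ with the following properties. We call the images of the chosen lanes under $\Phi$ \emph{wires}.
\begin{enumerate}
\item Each wire follows a walk in $G'$, and wires cross only inside discs.
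\item All the wires together visit each cell of $G'$ at most $C$ times. The wires of a road that meets $P\in\cY_R$ visit only cells within $\varrho$-distance $CR$ of $P$.
\item Each of the walks has length at most $Cm^{1/(s-1)}$.
\item Each wire of a left ring road visits at least $cm^{1/(s_1-1)}$ distinct cells between its last crossing with a wire of the bottom ring road and its first crossing with a wire of the top ring road.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1: disjoint paths in one road.} Let $H$ be the subgraph of $G'$ spanned by the cells that lie within a tenth of the road's width from its axis. Let $H_0$ and $H_1$ consist of the cells that lie within this distance of the two endpoints of the axis.

Fix a small $\eta>0$. Divide the axis by a bounded number of points, consecutive ones being at $\varrho$-distance at most $\eta R$. Choose a random point in the ball of radius $\eta R$ about each. Join consecutive random points by the $t$-chains of Proposition \ref{prop:pencil}, with $t=cR/T$. By (Y1), consecutive points of the resulting chain lie in touching cells of $G'$. If $\eta$ is small and $T$ is large, the cells that meet the chain, together with their neighbours, contain a path in $H$ from $H_0$ to $H_1$.

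By \eqref{eq:spread}, any given cell lies on this path with probability at most $CT^{-a}$. So every set of vertices that separates $H_0$ from $H_1$ in $H$ has at least $cT^a$ elements. Put $m=\lfloor cT^a/2\rfloor$. By Menger's theorem, $H$ contains $2m$ vertex-disjoint paths from $H_0$ to $H_1$.

Realize these paths as polygonal arcs in the thickening of $G'$, and keep from each a subarc that crosses the road from end to end. Do this in every road, in general position, with crossings and endpoints inside discs. We call these arcs wires already. They are properly embedded in the surface $\Sigma$ that is the union of the roads, and each is isotopic to a lane. Each band of $G'$ is traversed at most twice in total.

\emph{Step 2: removing extra crossings.} Two wires $h,v$ of crossing roads cross an odd number of times. If they cross more than once, they bound a bigon in $\Sigma$, by the bigon criterion \cite[Section 1.2]{FM}. Among the bigons inside it that are bounded by two wires, take a minimal one. Wires of horizontal roads meet only wires of vertical roads. So a wire that enters a bigon through one side leaves it through the same side, and cuts off a smaller bigon. Hence no wire enters the minimal bigon.

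Exchange the two sides of this bigon between its two wires, and separate the wires at its corners. This removes two crossings. It changes neither the isotopy class of any wire nor the total number of traversals of any band. Every other crossing stays where it was and belongs to the same two wires as before. In particular, it remains true that wires cross only in the junction of their roads.

Each wire of the minimal bigon equals or crosses $h$ or $v$. So its road meets the road of $h$ or that of $v$. Thus finitely many exchanges, all among the roads that meet one of the two roads of a given junction, make every pair of wires at that junction cross exactly once. Colour the junctions with a bounded number of colours so that these sets of roads are disjoint for junctions of the same colour, and treat one colour after another. A piece of an original wire is then passed only to roads a bounded number of junctions away. This gives (1) and (2).

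Now any two wires of crossing roads cross exactly once, all other pairs are disjoint, and each wire is isotopic to a lane. Such a system of arcs in minimal position is ambient isotopic in $\Sigma$ to the system of lanes. One first straightens the horizontal wires, and then the pieces into which they cut the vertical ones; compare \cite[Lemma 2.9]{FM}. The isotopy extends to the plane and gives $\Phi$.

\emph{Step 3: discarding wires.} By (2) and (Y2), the walks of the $2m$ wires of a road have total length at most $CT^D$. So all but $m/2$ of them have length at most $CT^{D-a}\asymp m^{1/(s-1)}$.

Consider the left ring road of $P$. For any cell $P'$ put $\Delta(P')=\diam_{d_1}(P'\cap Y)$. The interior of $P'$ contains a $d_1$-ball of radius $c\Delta(P')$. So Ahlfors regularity and (Y1) give
$$\sum_{P'}\Delta(P')^{s_1}\le C\Delta(P)^{s_1},$$
where the sum is over the cells of $G'$ within $\varrho$-distance $CR$ of $P$. The part of a wire described in (4) has its endpoints in the bottom and top junctions. Hence the cells it visits satisfy $\sum\Delta(P')\ge c\Delta(P)$. If there are at most $k$ of them, H\"older's inequality gives
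$$\sum\Delta(P')^{s_1}\ge ck^{1-s_1}\Delta(P)^{s_1}.$$
By (2), this happens for at most $Ck^{s_1-1}$ wires. For $k=cm^{1/(s_1-1)}$ this is at most $m/2$. So each road has $m$ wires that satisfy (3) and (4), and we keep only these.
\end{proof}

\section{Quasisymmetric universality}\label{sec:proofs}

Both proofs parametrize a chain or walk $(y_0,\dots,y_k)$, $k\le L$, with a \emph{random delay}. Put $y_i=y_0$ for $i<0$ and $y_i=y_k$ for $i>k$. Choose $U$ uniformly from $\{0,\dots,L\}$, and send $i\in\{0,\dots,2L\}$ to $y_{i-U}$. Then $0$ goes to $y_0$ and $2L$ goes to $y_k$. For fixed $i$, each interior position of the chain is selected with probability at most $1/L$.

\begin{proof}[Proof of Theorem \ref{thm:carpet}]
We keep the notation of Sections \ref{sec:graphs} and \ref{sec:roads}. Say that a map $g:N_r\to G_R$ \emph{induces} $f:X\to Y$ if every $x\in X$ lies in a square of $\cX_r$ having a corner $v$ with $f(x)\in g(v)$. Let $\cS(r,R,M)$ consist of the maps induced by planar maps whose fibres have at most $M$ vertices. A constant map $g$ is planar, so one of these sets is nonempty. Condition (A0) of Proposition \ref{prop:iteration} follows from (X1). We verify the other two conditions.

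\emph{Spreading.} Let $f\in\cS(r,R,2M)$ be induced by $g$. Let $T$ be large, take $m$ and $\Phi$ from Lemma \ref{lem:wires}, and assume $M\ge m$. Draw $N_r$ as in Lemma \ref{lem:drawing}. In each road, assign the lanes of the drawing to the $m$ chosen lanes by a nondecreasing map whose fibres have at most $CM/m$ elements. Move each lane very close to its assigned lane, preserving the order, and apply $\Phi$. Each segment of the drawing now follows part of the walk of a wire. Each track visits at least $k=\lceil cm^{1/(s_1-1)}\rceil$ distinct cells.

For each vertex $v$ of $N_r$, choose independently a uniform cell $\xi_v$ among the distinct cells visited by its track. Contract $\tau_v$ to a point of the track in the disc of $\xi_v$, prolonging the incident arcs side by side along $\tau_v$. This gives an isotopic copy of $N_r$ in the thickening of $G'$. Each edge $vw$ follows a walk from $\xi_v$ to $\xi_w$ of length at most $L=\lceil Cm^{1/(s-1)}\rceil$, which visits each cell at most $C$ times. Independent random delays on the edges give a planar map $g^*:N_r^{(2L)}\to G'$. Put $\Lambda=2C_0L$, take $\pi:N_{r/\Lambda}\to N_r^{(2L)}$ from Lemma \ref{lem:source}, and set
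$$g'=g^*\circ\pi:N_{r/\Lambda}\to G_{R/T}.$$
For every outcome of the random choices, $g'$ is planar. By Lemmas \ref{lem:source} and \ref{lem:wires}(2), any map induced by $g'$ is within $CR$ of $f$.

For a cell $P'$ of $G'$, let $Z_{P'}$ be the number of vertices that $g'$ sends to $P'$. At most $C$ wires visit $P'$, and each carries at most $CM/m$ segments. So at most $CM/m$ edges $e=vw$ are such that $\tau_v\cup\gamma_e\cup\tau_w$ visits $P'$. The map $\pi$ sends at most $C\Lambda^q$ vertices into each of these edges. Each such vertex goes to $P'$ with probability at most $2/k+C/L\le C/k$. Therefore
$$\E Z_{P'}\le C\,\frac Mm\,\frac{\Lambda^q}k\le CM\,m^{\frac q{s-1}-1-\frac1{s_1-1}}.$$
By \eqref{eq:exponents}, we can fix $T$, independently of $r$, $R$ and $M$, so that this is at most $M/2$.

The number $Z_{P'}$ depends only on the choices made for the vertices and edges that $g$ sends to within $CR$ of $P'$. There are at most $CM$ of these. One choice changes $Z_{P'}$ by at most $C\Lambda^q$, and $Z_{P'}$ shares choices with the numbers of at most $CT^D$ other cells. So Lemma \ref{lem:LLL} applies with a constant $K$ that depends only on $T$. For large $M$, some outcome has $Z_{P'}\le M$ for all $P'$. This proves (A1).

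\emph{Separation.} Let $f\in\cS(r,R,M)$ be induced by $g$, and draw $N_r$ as in Lemma \ref{lem:drawing}. Up to similarity, there are finitely many configurations of a road and the cells it meets. For each of them fix $\lceil CM\rceil$ exact lanes, and move the drawing onto these. The drawing now lies in $Y$.

For an edge $e=vw$ put $E_e=\tau_v\cup\gamma_e\cup\tau_w$. If $e$ and $e'$ have no common vertex, then $E_e$ and $E_{e'}$ are disjoint subgraphs of the fixed system of lanes. This system has finitely many local configurations up to similarity. So a point of $E_e$ in a cell $P$ is at Euclidean distance at least $c(M)\ell(P)$ from $E_{e'}$. Hence
$$\dist_\varrho(E_e,E_{e'})\ge2c_MR$$
for some $c_M>0$ that depends only on $M$.

Let $T_1\ge2/c_M$. Exact lanes lie in $Y$ and on no grid line. So they pass from one cell of $\cY_{R/T_1}$ to the next across a common segment, and they cross each other in the interiors of cells. Thus the drawing lies in a thickening of $G_{R/T_1}$. After contracting the trees, each edge $e$ follows a walk of length at most $L=\lceil CT_1^D\rceil$ through cells that meet $E_e$. This gives a planar map $N_r^{(L)}\to G_{R/T_1}$. Compose it with the map of Lemma \ref{lem:source} for $\Lambda_1=C_0L$.

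The result is planar, and its fibres have at most $M_1=CM\Lambda_1^q$ vertices. A map $f'$ induced by it is within $CR$ of $f$. Each $x\in X$ lies in a square $S\in\cX_r$ such that $f'(x)$ is within $R/T_1$ of $E_e$ for some edge $e\subset\partial S$. If $d_X(x,x')>r$, the squares for $x$ and $x'$ are disjoint, and so
$$\varrho(f'(x),f'(x'))\ge2c_MR-2R/T_1\ge c_MR.$$
This proves (A2).

Proposition \ref{prop:iteration} gives a quasisymmetric embedding of $(X,d_X)$ into $(Y,\varrho)$. Both metrics are equivalent to the Euclidean ones, so the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:menger}]
Choose an equivalent metric $d_X$ on $X$ and numbers $q$ and $s>1$ with
$$\dim_A(X,d_X)<q<s<\Cdim Y.$$
Let $\varrho$, $D$ and $a$ be given by Proposition \ref{prop:pencil}. Let $\cS(r,R,M)$ consist of the maps $f:X\to Y$ with two properties: $d_X(x,x')\le r$ implies $\varrho(f(x),f(x'))\le R$, and the preimage of each ball of radius $R$ is covered by at most $M$ balls of radius $r$. We take $r_0>\diam X$ and $R_0$ small. Then constant maps lie in $\cS(r_0,R_0,1)$, and (A0) is clear. In both steps below we use $N$, $x_v$ and $\pi$ from Lemma \ref{lem:nerve} at scale $r$. Note that a ball of radius $O(R)$ contains $f(x_v)$ for at most $CM$ vertices $v$.

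\emph{Spreading.} Let $f\in\cS(r,R,2M)$ and $t=R/T$. For each vertex $v$, choose independently a random point $\xi_v$ of $B(f(x_v),R)$. For each edge $vw$, join $\xi_v$ to $\xi_w$ by the random $t$-chain of Proposition \ref{prop:pencil}, using an independent source of randomness. It has at most $L=\lceil CT^{D/s}\rceil$ steps. Parametrize it with a random delay. If $\pi(x)$ is the point $u\in[0,1]$ of this edge, let $f'(x)$ be the point with parameter $\lfloor2Lu\rfloor$. This is consistent at the vertices, and $f'$ is within $CR$ of $f$. By Lemma \ref{lem:nerve}(3), for $\Lambda=CL$ we have $\varrho(f'(x),f'(x'))\le t$ whenever $d_X(x,x')\le r/\Lambda$.

By \eqref{eq:spread}, for all $x\in X$ and $z\in Y$,
$$\mathbb P\big(f'(x)\in B(z,3t)\big)\le CT^{-D}+CT^{-a}/L\le CT^{-D}.$$
Fix an $(r/\Lambda)$-net of $X$. For $z$ in a $t$-net of $Y$, let $Z_z$ count the points of the first net that $f'$ sends into $B(z,3t)$. Only points of $f^{-1}(B(z,CR))$ can contribute, so
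$$\E Z_z\le CM\Lambda^qT^{-D}\le CMT^{D(q/s-1)}.$$
Fix $T$ so that this is at most $M/2$. The number $Z_z$ depends on at most $CM$ independent choices, each of which changes it by at most $C\Lambda^q$. It shares choices with at most $CT^D$ other $Z_{z'}$. By Lemma \ref{lem:LLL}, for large $M$ some outcome has $Z_z\le M$ for all $z$. If $z$ is within $t$ of $y$, then $f'^{-1}(B(y,t))$ is covered by the balls of radius $r/\Lambda$ about the points counted by $Z_z$. So $f'\in\cS(r/\Lambda,R/T,M)$, which proves (A1).

\emph{Separation.} Let $f\in\cS(r,R,M)$. Send each vertex $v$ of $N$ to $f(x_v)$, and each edge to a path of diameter at most $CR$ between the images of its ends. Call a pair of vertex-disjoint edges \emph{near} if their paths are within distance $R$. Each edge belongs to at most $CM$ near pairs. So we can colour the near pairs with a number of colours depending only on $M$, in such a way that distinct pairs of the same colour involve no common vertex.

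Treat the colours in turn. For colour $i$, apply Lemma \ref{lem:arcs} with parameter $\varepsilon_i$, in a ball of radius $CR$, to the current paths of each pair of that colour. Replace these paths by the separated ones. Prolong the other paths at the displaced vertices, using linear connectedness. Every path then lies within $C\varepsilon_iR$ of its previous position, and the pairs of colour $i$ are at least $c(\varepsilon_i)R$ apart. Choose the $\varepsilon_i$ successively so small that
$$C\sum_i\varepsilon_i\le\frac14,\qquad C\sum_{j>i}\varepsilon_j\le\frac{c(\varepsilon_i)}4.$$
At the end, the paths of any two vertex-disjoint edges are at least $c_MR$ apart, where $c_M>0$ depends only on $M$.

Given $T_1$, each path contains an $(R/T_1)$-chain between its endpoints with at most $L=\lceil CT_1^D\rceil$ steps; a chain with the fewest points will do. Repeat its last point to write it as $(y_0,\dots,y_L)$. Put $f'(x)=y_{\lfloor Lu\rfloor}$ if $\pi(x)$ is the point $u$ of the corresponding edge. Then $f'$ is within $CR$ of $f$, and it belongs to $\cS(r/\Lambda_1,R/T_1,M_1)$ for $\Lambda_1=CL$ and $M_1=CM\Lambda_1^q$. If $d_X(x,x')>4r$, then $\pi(x)$ and $\pi(x')$ lie on vertex-disjoint edges, so $\varrho(f'(x),f'(x'))\ge c_MR$. This proves (A2), and Proposition \ref{prop:iteration} completes the proof.
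\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:order}]
The first assertion follows from Theorem \ref{thm:carpet} and \eqref{eq:mono}. The carpet $S_m$ contains the product of an interval with a self-similar Cantor set of dimension $\log(m-1)/\log m$. So $\Cdim S_m>1.86$ for $m\ge5$, and $\Cdim S_m>1.92$ for $m\ge7$. On the other hand, $\Cdim S_3<1.86$ by \cite{Kw}, and $\Cdim F_{5,1}\le\log21/\log5<1.9$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:product}]
By \eqref{eq:mono}, the supremum is at most $\Cdim Y$. Let $1+\beta<\Cdim Y$. The space $C_\beta\times[0,1]$ has Nagata dimension one, so Theorem \ref{thm:menger} applies to it. If $Y$ is a square carpet, then $\beta<1$, and $C_\beta$ is bi-Lipschitz equivalent to a subset of $[0,1]$. We apply Theorem \ref{thm:carpet} to the continuum $(C_\beta\times[0,1])\cup([0,1]\times\{0\})$, whose Assouad dimension is $1+\beta$. Finally, Cheeger and Eriksson-Bique \cite{CE} constructed, for every $q\in(1,2)$, Ahlfors $q$-regular $q$-Loewner carpets that embed quasisymmetrically in the plane. Theorem \ref{thm:carpet} applies to their images when $q<\Cdim Y$.
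\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:groups}]
The boundary $\partial\Gamma$ has Nagata dimension at most one \cite{BL}, and $\partial\Gamma'$ is approximately self-similar \cite{BK}. Theorem \ref{thm:menger} gives a quasisymmetric embedding $\partial\Gamma\to\partial\Gamma'$. It is a power quasisymmetry because $\partial\Gamma$ is uniformly perfect \cite{He}. By the extension theorem of Bonk and Schramm \cite{BS}, it is induced by a quasi-isometric embedding.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} N. Alon and J. Spencer, \emph{The probabilistic method}, 4th ed., Wiley, 2016.

\bibitem{AE} R. Anttila and S. Eriksson-Bique, \emph{The combinatorial Loewner property and super-multiplicativity inequalities for symmetric self-similar metric spaces}, arXiv:2408.15692.

\bibitem{BB} M. Barlow and R. Bass, \emph{Brownian motion and harmonic analysis on Sierpinski carpets}, Canad. J. Math. 51 (1999).

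\bibitem{Be} M. Bestvina, \emph{Characterizing $k$-dimensional universal Menger compacta}, Mem. Amer. Math. Soc. 71 (1988).

\bibitem{Bo} M. Bonk, \emph{Quasiconformal geometry of fractals}, Proc. ICM Madrid, Vol. II, Eur. Math. Soc., 2006.

\bibitem{BM1} M. Bonk and S. Merenkov, \emph{Quasisymmetric rigidity of square Sierpi\'nski carpets}, Ann. of Math. 177 (2013).

\bibitem{BM2} M. Bonk and S. Merenkov, \emph{Square Sierpi\'nski carpets and Latt\`es maps}, Math. Z. 296 (2020).

\bibitem{BS} M. Bonk and O. Schramm, \emph{Embeddings of Gromov hyperbolic spaces}, Geom. Funct. Anal. 10 (2000).

\bibitem{BK} M. Bourdon and B. Kleiner, \emph{Combinatorial modulus, the combinatorial Loewner property, and Coxeter groups}, Groups Geom. Dyn. 7 (2013).

\bibitem{BL} S. Buyalo and N. Lebedeva, \emph{Dimensions of locally and asymptotically self-similar spaces}, St. Petersburg Math. J. 19 (2008).

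\bibitem{Ca} M. Carrasco Piaggio, \emph{On the conformal gauge of a compact metric space}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013).

\bibitem{CE} J. Cheeger and S. Eriksson-Bique, \emph{Thin Loewner carpets and their quasisymmetric embeddings in $S^2$}, Comm. Pure Appl. Math. 76 (2023).

\bibitem{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton Univ. Press, 2012.

\bibitem{GG} M. Gromov and L. Guth, \emph{Generalizations of the Kolmogorov--Barzdin embedding estimates}, Duke Math. J. 161 (2012).

\bibitem{Ha} P. Ha\"{\i}ssinsky, \emph{Hyperbolic groups with planar boundaries}, Invent. Math. 201 (2015).

\bibitem{He} J. Heinonen, \emph{Lectures on analysis on metric spaces}, Springer, 2001.

\bibitem{KL} S. Keith and T. Laakso, \emph{Conformal Assouad dimension and modulus}, Geom. Funct. Anal. 14 (2004).

\bibitem{Kw} J. Kwapisz, \emph{Conformal dimension via $p$-resistance: Sierpi\'nski carpet}, Ann. Acad. Sci. Fenn. Math. 45 (2020).

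\bibitem{LS} U. Lang and T. Schlichenmaier, \emph{Nagata dimension, quasisymmetric embeddings, and Lipschitz extensions}, Int. Math. Res. Not. (2005).

\bibitem{LR} E. Le Donne and T. Rajala, \emph{Assouad dimension, Nagata dimension, and uniformly close metric tangents}, Indiana Univ. Math. J. 64 (2015).

\bibitem{LMR} F. T. Leighton, B. Maggs and S. Rao, \emph{Packet routing and job-shop scheduling in $O(\text{congestion}+\text{dilation})$ steps}, Combinatorica 14 (1994).

\bibitem{Ma} J. Mackay, \emph{Spaces and groups with conformal dimension greater than one}, Duke Math. J. 153 (2010).

\bibitem{MT} J. Mackay and J. Tyson, \emph{Conformal dimension: theory and application}, Amer. Math. Soc., 2010.

\bibitem{NN} A. Naor and O. Neiman, \emph{Assouad's theorem with dimension independent of the snowflaking}, Rev. Mat. Iberoam. 28 (2012).

\bibitem{Se} S. Semmes, \emph{Finding curves on general spaces through quantitative topology, with applications to Sobolev and Poincar\'e inequalities}, Selecta Math. 2 (1996).

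\bibitem{WW} X. Wang and F. Wen, \emph{Quasisymmetry of self-similar carpets}, arXiv:2611.13725.

\bibitem{ZS} J. Zeng and W. Su, \emph{Quasisymmetric rigidity of Sierpi\'nski carpets $F_{n,p}$}, Ergodic Theory Dynam. Systems 35 (2015).

\end{thebibliography}

\end{document}
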